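\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\swapnumbers
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{ques}[theo]{Question}
\newcommand{\rem}{\smallskip\noindent\textit{Remark:} }
\newcommand{\Qm}{\mathbb Q}
\newcommand{\Zm}{\mathbb Z}
\newcommand{\Rm}{\mathbb R}
\newcommand{\Dm}{\mathbb D}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\OC}{\mathcal O}
\newcommand{\TC}{\mathcal T}
\newcommand{\pf}{\mathfrak p}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Totally geodesic surfaces and congruence subgroups]{Totally geodesic surfaces and congruence subgroups of arithmetic hyperbolic lattices}
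\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every arithmetic lattice of simplest type in $SO(n,1)$ or $SU(n,1)$, and every lattice in $Sp(n,1)$ with $n\geq2$, is generated up to finite index by its arithmetic Fuchsian subgroups. For congruence lattices in the first two families, the subgroup so generated is again a congruence subgroup. This gives a Lefschetz property for the fundamental group, and hence for $H^1$ with torsion coefficients. We also determine the finite covers that are congruence over every totally geodesic surface. For ball quotients they are the congruence covers; for real hyperbolic manifolds the only others come from Kubota symbols.
\end{abstract}

\maketitle

\section*{Introduction}

In the work reported in \cite{Ch}, Chinburg and Stover consider the problem of generating an arithmetic lattice $\Gamma$ by small arithmetic subgroups. For a compact arithmetic quotient of the complex $2$-ball containing a totally geodesic curve, they use weak Lefschetz theorems going back to Nori \cite{No} to show that the fundamental group of a suitable finite union of such curves has image of finite index in $\Gamma$. That group also contains the loops of the incidence graph of the curves, so there remains the question whether the Fuchsian subgroups alone suffice. The same question arises for real hyperbolic manifolds, where algebraic geometry is not available. The subgroup in question is normal, which would settle the matter in higher rank. A lattice of rank one, however, has many infinite normal subgroups of infinite index.

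The analogue for cohomology with complex coefficients is the \emph{Lefschetz property}: a class of small degree is detected on totally geodesic submanifolds. For ball quotients it is due to Oda \cite{Od} in degree one and to Venkataramana \cite{Ve1} in general. For real hyperbolic congruence manifolds it was studied by Bergeron \cite{Be}, and deduced by Bergeron and Clozel \cite{BC} from Arthur's classification. These arguments see neither torsion classes nor non-abelian covers. Our first aim is to answer the question above, which treats both. Theorems \ref{theo-index} and \ref{theo-congruence} contain the following statement.

\smallskip

\textit{Let $M$ be a real, complex or quaternionic hyperbolic manifold which is arithmetic of simplest type, compact or not. The fundamental groups of finitely many immersed totally geodesic surfaces generate a subgroup of finite index of $\pi_1(M)$. If $M$ is a real or complex congruence manifold, it has a congruence cover whose fundamental group is generated by such surface groups.}

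\smallskip

This applies to every arithmetic hyperbolic $3$-manifold containing a totally geodesic surface of finite area, in particular to the Bianchi manifolds. The generators we use are \emph{transvections}, that is, translations along a geodesic with trivial holonomy.

Once surfaces are known to detect covers, one can ask whether they detect the congruence property. Suppose that a finite cover of $M$ is a congruence cover over each totally geodesic surface, with no assumption on how the level depends on the surface. Is it a congruence cover? Theorem \ref{theo-hartogs} gives the complete answer, which can be summarized as follows.

\smallskip

\noindent\textbf{Theorem.} \textit{Let $\Delta$ be an arithmetic subgroup of simplest type of $SU(n,1)$, $n\geq 2$, or of $\Spin(n,1)$, $n\geq3$, whose arithmetic Fuchsian subgroups are all congruence. In the first case $\Delta$ is a congruence subgroup. In the second it has index at most $w$ in a congruence subgroup, and this bound is attained. Here $w=2$, except that $w=4$ or $6$ when $n=3$ and the invariant trace field is $\Qm(\sqrt{-1})$ or $\Qm(\sqrt{-3})$.}

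\smallskip

The exceptional subgroups come from characters generalizing the power residue symbol of Kubota \cite{Ku}. These characters are thus characterized geometrically.

The proofs start from the fact that the commutator of an element of $\Gamma$ with the geodesic symmetry at a rational point lies in a Fuchsian subgroup. The use of reflections to prove that a congruence kernel is central goes back to Kneser \cite{Kn}, who worked in higher rank. In rank one the congruence kernel is in general not central, and we apply the idea to two of its quotients. We then conclude with the computation of the metaplectic kernel by Prasad and Rapinchuk \cite{PR1} and with amalgam arguments in the manner of Ihara and Serre \cite{Se1,Se2}. The absence of a bound on the levels in the last theorem is handled by the local computations of \S\ref{para-local}.

Our results concern the fundamental group and cohomology in degree one. In \S\ref{para-question} we state the corresponding question in higher degree, which we leave open.

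\tableofcontents

\section{Background on lattices of simplest type}

\subsection{Hermitian spaces and their groups}

Let $F$ be a totally real field, $v_0$ a real place of $F$ and $\Af$ its ring of finite adeles. We distinguish three cases:
\begin{itemize}
\item[(R)] $\Dm=F$ and $n\geq3$;
\item[(C)] $\Dm$ is a totally imaginary quadratic extension of $F$ and $n\geq 2$;
\item[(H)] $\Dm$ is a totally definite quaternion algebra over $F$ and $n\geq2$.
\end{itemize}
Let $V$ be a right $\Dm$-vector space of dimension $n+1$. It carries a hermitian form $\langle\ ,\ \rangle$, linear in the second variable, of signature $(n,1)$ at $v_0$ and positive definite at the other real places. The hyperbolic space $X$ is the set of negative lines of $V\otimes_{F,v_0}\Rm$.

\begin{nota}
We write $G$ for the simply connected $F$-group $\Spin(V)$, $SU(V)$ or $U(V)$, according to the case. Then $G=\mathrm{Res}_{k/F}G_0$ with $G_0$ absolutely almost simple over a number field $k$. We have $k=F$, except in case (R) with $n=3$. There $k=F(\sqrt{\det V})$ has exactly one complex place, and $G_0$ is the norm one group of a quaternion algebra over $k$.
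\end{nota}

A \emph{congruence subgroup} is a group $G(F)\cap K$ with $K\subset G(\Af)$ compact open. An \emph{arithmetic subgroup} is a subgroup of $G(F)$ commensurable with these; it is finitely generated. A lattice of isometries of $X$ is \emph{of simplest type} if it is commensurable, up to conjugation, with the image of an arithmetic subgroup for some choice of the above data. By strong approximation, $G(F)$ is dense in $G(\Af)$.

\rem every lattice in $Sp(n,1)$ with $n\geq2$ is arithmetic \cite{Co,GS}, and is therefore of simplest type by the classification of forms of type $C$. The arithmetic Kleinian groups of simplest type are those containing a Fuchsian lattice, cf. \cite[Chapters 9 and 10]{MR}.

\subsection{Fuchsian subgroups}

A vector $x\in V$ is \emph{timelike} if $\langle x,x\rangle$ is negative at $v_0$. A subspace containing such a vector is non-degenerate, because $x^\perp$ is positive definite at $v_0$.

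\begin{defi}\label{defi-fuchs}
A \emph{Fuchsian subgroup} of $G$ is an $F$-subgroup $H$ of one of the following forms, where $W$ contains a timelike vector and $H$ acts trivially on $W^\perp$:
\begin{itemize}
\item in case (R), $H=\Spin(W)$ with $W\subset V$ of dimension $3$;
\item in case (C), $H=SU(W)$ with $W\subset V$ of dimension $2$;
\item in case (H), $H=SU(W)$ with $W=xE+x'E$, where $E\subset\Dm$ is a quadratic extension of $F$, the vectors $x,x'$ are independent over $\Dm$, and $\langle x,x'\rangle\in E$.
\end{itemize}
\end{defi}

Such an $H$ is a form of $SL_2$ which is split at $v_0$ and compact at the other real places. In particular $H(F)$ is dense in $H(\Af)$. The group $H$ preserves a totally geodesic hyperbolic plane $X_H\subset X$, which is holomorphic in case (C). For $\Gamma$ arithmetic, $\Gamma\cap H(F)$ acts on $X_H$ with finite covolume. These are the arithmetic Fuchsian subgroups of the introduction.

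\subsection{Normal subgroups}

Let $T$ be the finite set of finite places of $k$ at which $G_0$ is anisotropic. It is empty unless $k\neq F$. We write $G(\Af)=G_T\times G^T$, where $G_T=\prod_{\mathfrak P\in T}G_0(k_{\mathfrak P})$ is compact. The groups $G_0(k_{\mathfrak P})$ with $\mathfrak P\notin T$ are perfect.

The next statement is the Margulis--Platonov conjecture, which is a theorem for all the groups considered here.

\begin{theo}[cf. {\cite[Chapter 9]{PlR}}]\label{theo-MP}
Every non-central normal subgroup of $G(F)$ is the inverse image of an open normal subgroup of $G_T$. In particular it has finite index and contains a congruence subgroup. The same holds for every Fuchsian subgroup $H$ in place of $G$.
\end{theo}

\rem it follows that every homomorphism from $G(F)$ or $H(F)$ to an abelian group vanishes on a congruence subgroup.

\section{Background on congruence kernels}

The material of this section is standard for the family of all arithmetic subgroups, cf. \cite{Se1,PR2}. We need it for smaller families, so we include the short proofs.

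\subsection{Completions}

\begin{defi}
A family $\TC$ of arithmetic subgroups is \emph{admissible} if it contains the congruence subgroups and is stable under finite intersections and under conjugation by $G(F)$.
\end{defi}

Such a family is a basis of neighbourhoods of $1$ for a group topology on $G(F)$. The completion $\wh G$ is locally compact and second countable. The closures $\wh\Delta$ of the groups $\Delta\in\TC$ are compact open, form a basis of neighbourhoods of $1$, and satisfy $\wh\Delta\cap G(F)=\Delta$. There is an exact sequence of topological groups
$$1\longrightarrow C\longrightarrow \wh G\stackrel{\pi}{\longrightarrow}G(\Af)\longrightarrow1,$$
in which $C=C(\TC)$ is the intersection of the $\wh\Gamma$ for $\Gamma$ congruence. The group $C$ is profinite. It is trivial if and only if all members of $\TC$ are congruence subgroups.

\begin{lemm}\label{lem-central}
If a non-central normal subgroup $N$ of $G(F)$ centralizes $C$, then $C$ is central in $\wh G$.
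\end{lemm}

\begin{proof}
By \ref{theo-MP}, the closure of $N$ contains $P=\pi^{-1}(G^T)$. Hence $C$ is central in $P$.

Let $P'$ be the closure of $[P,P]$. It is normal in $\wh G$. Its image under the proper map $\pi$ is closed, and so equals $G^T$. Therefore $\wh G/P'$ is profinite. An open normal subgroup of $\wh G$ containing $P'$ meets $G(F)$ in a normal subgroup of finite index. By \ref{theo-MP} it contains a congruence subgroup, and hence it contains $C$. Thus $C\subset P'$.

For $g\in\pi^{-1}(G_T)$, the map $u\mapsto[g,u]$ is a continuous homomorphism from $P$ to the abelian group $C$. It vanishes on $P'$, so $g$ centralizes $C$. Finally $\wh G$ is generated by $P$ and $\pi^{-1}(G_T)$.
\end{proof}

\subsection{The metaplectic kernel}

Let $S$ be a finite set of places of $k$, and $\mathbb A_k^S$ the ring of adeles away from $S$. We write $M(S,G_0)$ for the group of classes of topological central extensions of $G_0(\mathbb A_k^S)$ by $\Rm/\Zm$ which split over $G_0(k)$. When $S$ is the set of archimedean places we denote it by $M(G)$, and we define $M(H)$ in the same way.

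\begin{theo}[{\cite{PR1}}, using \cite{De}]\label{theo-PR}
For the groups $G_0$ above, and likewise for the Fuchsian subgroups, the following hold.
\begin{itemize}
\item[(i)] $M(S,G_0)$ is trivial if $S$ contains a finite place at which $G_0$ is isotropic, or a real place $v$ such that $G_0(k_v)$ is not topologically simply connected.
\item[(ii)] $M(\emptyset,G_0)$ is cyclic, of order the number $w$ of roots of unity in $k$.
\end{itemize}
\end{theo}

Neither $SU(n,1)$ nor $SL_2(\Rm)$ is simply connected. So $M(G)=0$ in case (C), and $M(H)=0$ for every Fuchsian $H$. In case (R) the semisimple Lie group $G(F\otimes\Rm)$ is connected and simply connected, so its central extensions split uniquely. Hence $M(G)=M(\emptyset,G_0)$ is cyclic of order $w$.

\begin{lemm}\label{lem-meta}
Suppose that $C$ is central. For a continuous character $\chi:C\to\Rm/\Zm$, let $e_\chi\in M(G)$ be the class of the push-out of $\wh G$ by $\chi$.
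\begin{itemize}
\item[(i)] The homomorphism $\chi\mapsto e_\chi$ is injective.
\item[(ii)] If $e_\chi$ splits over $G_0(k_{\mathfrak P})$ for some finite place $\mathfrak P\notin T$, then $\chi=0$.
\end{itemize}
\end{lemm}

\begin{proof}
(i) If $e_\chi=0$, then $\chi$ extends to a continuous character of $\wh G$. This character vanishes on a congruence subgroup by \ref{theo-MP}, hence on $C$.

(ii) The section over $G_0(k_{\mathfrak P})$ is unique because this group is perfect. Its image is therefore a closed normal subgroup of the extension. Dividing by it, we see that $e_\chi$ is inflated from a class of $M(S,G_0)$, where $S$ consists of $\mathfrak P$ and the archimedean places. That group is trivial by \ref{theo-PR}, and (i) applies.
\end{proof}

We shall also use the following result of Moore.

\begin{theo}[{\cite[Chapter III]{Mo}}, cf. {\cite[\S1]{PR1}}]\label{theo-moore}
Let $\mathbf G$ be a split, simply connected, almost simple group over a $p$-adic field $\mathbf k$. A topological central extension of $\mathbf G(\mathbf k)$ by $\Rm/\Zm$ is trivial if it splits over the subgroup $SL_2(\mathbf k)$ attached to a long root.
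\end{theo}

\section{Complements on transvections}

\subsection{Symmetries and commutators}

For $x$ timelike, the reflection
$$s_x(u)=u-2x\langle x,x\rangle^{-1}\langle x,u\rangle$$
acts on $X$ as the geodesic symmetry at the point defined by $x$. We also write $s_x$ for the $F$-automorphism of $G$ that it induces by conjugation, and call it a \emph{symmetry}. In case (R) this automorphism is conjugation by $x$ in the Clifford algebra $\Cl(V)$.

\begin{defi}
A \emph{transvection} is an element of the form
$$t_x(g)=g\,s_x(g)^{-1},\qquad g\in G(F),\quad x\text{ timelike}.$$
For $\Gamma$ arithmetic, $\Gamma^\flat$ denotes the subgroup generated by the transvections which lie in $\Gamma$.
\end{defi}

One checks directly that
$$\Int(t_x(g))=s_{gx}s_x,\qquad a\,t_x(g)\,a^{-1}=t_{ax}(aga^{-1}),\qquad s_y(t_x(g))=t_{s_yx}(s_y(g)).$$
The operation $\Gamma\mapsto\Gamma^\flat$ therefore commutes with symmetries and with conjugation by $G(F)$. It also preserves inclusions. In particular $\Gamma^\flat$ is normal in $\Gamma$.

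\begin{lemm}\label{lem-in-fuchs}
Every transvection lies in a Fuchsian subgroup. In cases (R) and (C), $t_x(g)$ lies in the Fuchsian subgroup attached to any $W$ as in \ref{defi-fuchs} which contains $x$ and $gx$.
\end{lemm}

\begin{proof}
In case (R), $t_x(g)=(gxg^{-1})x^{-1}$ is the Clifford product of two vectors of $W$, and it has norm one.

In the other cases $t_x(g)$ is the product of the reflections $s_{gx}$ and $s_x$. This settles (C). In case (H) we may assume that $x$ and $gx$ are independent, since otherwise $t_x(g)=1$. Choose a non-zero multiple $x'$ of $gx$ with $\langle x,x'\rangle\in F$, and any $E$. Both reflections preserve $xE+x'E$ and have determinant $-1$ on it.
\end{proof}

\begin{nota}
Let $R$ be the group of those $g\in G(F)$ for which $\Int(g)$ is a product of an even number of symmetries.
\end{nota}

The group $R$ is normal and contains the transvections, so it is non-central and \ref{theo-MP} applies to it.

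Let $g\in R$, and write $\Int(g)=s_{x_m}\cdots s_{x_1}$. For $\gamma\in G(F)$ put $\gamma_0=\gamma$ and $\gamma_j=s_{x_j}(\gamma_{j-1})$. Then
\begin{equation}\label{eq-telescope}
[\gamma,g]=\gamma_0\gamma_m^{-1}=t_{x_1}(\gamma_0)\,t_{x_2}(\gamma_1)\cdots t_{x_m}(\gamma_{m-1}).
\end{equation}

\begin{lemm}\label{lem-commutator}
Let $\Gamma$ be arithmetic and $g\in R$. There is a subgroup $\Gamma_g$ of finite index in $\Gamma$ such that $[\gamma,g]\in\Gamma^\flat$ for all $\gamma\in\Gamma_g$. If $\Gamma$ is congruence, so is $\Gamma_g$.
\end{lemm}

\begin{proof}
Take the set of $\gamma$ for which $\gamma_0,\dots,\gamma_m$ all lie in $\Gamma$. It is an intersection of finitely many images of $\Gamma$ under $F$-automorphisms of $G$. For such $\gamma$, each factor $t_{x_j}(\gamma_{j-1})=\gamma_{j-1}\gamma_j^{-1}$ of \eqref{eq-telescope} lies in $\Gamma$.
\end{proof}

\subsection{Two local computations}\label{para-local}

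Here we are in case (R) or (C). Fix a lattice $L\subset V$ over the ring of integers of $\Dm$.

\begin{nota}
For a finite place $v$ of $F$, let $K_v\subset G(F_v)$ be the stabilizer of $L_v$, and put $K_{H,v}=K_v\cap H(F_v)$. Let $y$ be timelike. We say that $v$ is \emph{good for $y$} if $v$ is odd and unramified in $\Dm$, the lattice $L_v$ is self-dual, $y\in L_v$, and $\langle y,y\rangle\in\OC_v^\times$.
\end{nota}

Almost all places are good for a given $y$. What matters in the next two lemmas is that they are uniform in $H$.

\begin{lemm}\label{lem-good}
Let $v$ be good for $y$, with residue characteristic $p$. Let $H$ be a Fuchsian subgroup whose space $W$ contains $y$, and let $f$ be a continuous homomorphism from $K_{H,v}$ to a finite group of order prime to $p$.
\begin{itemize}
\item[(i)] In case (C), $f$ is trivial.
\item[(ii)] In case (R), $f(u\,s_y(u))=1$ for all $u\in K_{H,v}$.
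\end{itemize}
\end{lemm}

\begin{proof}
Let $\varpi$ be a uniformizer of $F_v$. The lattice $L_W=L_v\cap W_v$ is a direct summand of $L_v$. As $p$ is odd, it has an orthogonal basis beginning with $y$. If $L_W$ is self-dual, then $K_{H,v}\simeq SL_2(\OC_v)$ is generated by pro-$p$ subgroups, and $f$ is trivial. Suppose from now on that $L_W$ is not self-dual.

(i) Let $y,e$ be the basis, so that $\varpi$ divides $\langle e,e\rangle$. Since $L_v$ is self-dual, there is $e^*\in L_v$ with $\langle y,e^*\rangle=0$ and $\langle e,e^*\rangle=1$. The orthogonal projection of $e^*$ to $W_v$ is $e\langle e,e\rangle^{-1}$.

An element $u\in K_{H,v}$ is trivial on $W_v^\perp$, so $(u-1)L_v\subset L_W$. Applying this to $e^*$ gives $(u-1)e\in\varpi L_W$. Since $u$ has determinant $1$ on $L_W$, it is unipotent on $L_W/\varpi L_W$, and hence on $L_v/\varpi L_v$. Thus $u$ topologically generates a pro-$p$ group, and $f(u)=1$.

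(ii) Let $y,e,e'$ be the basis, ordered so that $\varpi$ divides $\langle e',e'\rangle$. We have $K_v=G(F_v)\cap\Cl(L_v)$ and $\Cl(L_v)\cap\Cl(W_v)=\Cl(L_W)$. So $K_{H,v}$ is the group of norm one elements of the quaternion order $\mathcal A=\Cl^+(L_W)$. This order has basis $1,i,j,ij$, where
$$i=ye,\qquad j=ye',\qquad ij=-ji,\qquad j^2\in\varpi\OC_v .$$
The two-sided ideal $I=\varpi\mathcal A+j\mathcal A$ satisfies $I^2\subset\varpi\mathcal A$, so $1+I$ is a pro-$p$ group.

The quotient $\mathcal A/I$ has basis $1,i$ over the residue field. Both $s_y$ and the canonical involution $u\mapsto\bar u$ preserve $I$ and send $i$ to $-i$. They therefore agree on $\mathcal A/I$, and
$$u\,s_y(u)\equiv u\bar u=1\pmod I .$$
Hence $f(u\,s_y(u))=1$.
\end{proof}

\begin{lemm}\label{lem-bad}
Let $v$ be any finite place and $m\geq1$. There is an open subgroup $K_v(m)\subset K_v$ such that, for every Fuchsian $H$, each element of $K_v(m)\cap H(F_v)$ is an $m$-th power in $K_{H,v}$.
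\end{lemm}

\begin{proof}
Embed $G$ in some $GL_N$. If $u$ is close enough to $1$, the map $a\mapsto\exp(a\log u)$ is given by a power series converging on $m^{-1}\Zm_p$. We can also arrange that those of its values which lie in $G(F_v)$ lie in $K_v$. These conditions do not involve $H$.

Suppose moreover that $u\in H(F_v)$. A polynomial equation of $H$, composed with this series, vanishes at every $a\in\Zm$, and so vanishes identically. Thus $\exp(m^{-1}\log u)\in K_{H,v}$.
\end{proof}

\section{Generation by transvections}

\subsection{Finiteness of the index}

\begin{theo}\label{theo-index}
In each of the cases (R), (C), (H), and for every arithmetic subgroup $\Gamma$, the group $\Gamma^\flat$ has finite index in $\Gamma$. Consequently finitely many groups $\Gamma\cap H(F)$, with $H$ Fuchsian, generate a subgroup of finite index of $\Gamma$.
\end{theo}

\begin{proof}
Replacing $\Gamma$ by $\Gamma\cap R$, we may assume that $\Gamma\subset R$. Apply \ref{lem-commutator} to a finite set of generators of $\Gamma$. It shows that the centre of $\Gamma/\Gamma^\flat$ has finite index. By Schur's theorem the commutator subgroup of $\Gamma/\Gamma^\flat$ is finite.

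Suppose that $\Gamma/\Gamma^\flat$ is infinite. There is then a non-zero homomorphism $\varphi:\Gamma\to\Qm$ vanishing on $\Gamma^\flat$. By \ref{lem-commutator} again, for each $g\in R$ we have $\varphi(g\gamma g^{-1})=\varphi(\gamma)$ on a subgroup of finite index of $\Gamma$.

Let $\Gamma_1\subset R$ be arithmetic. Choose a normal subgroup $\Gamma_2$ of finite index in $\Gamma_1$ which is contained in $\Gamma$. Two homomorphisms to $\Qm$ that agree on a subgroup of finite index are equal, so $\varphi_{|\Gamma_2}$ is invariant under $\Gamma_1$. Since $H^1(\Gamma_1,\Qm)=H^1(\Gamma_2,\Qm)^{\Gamma_1}$, there is a unique homomorphism $\varphi_{\Gamma_1}:\Gamma_1\to\Qm$ agreeing with $\varphi$ on a subgroup of finite index. The $\varphi_{\Gamma_1}$ are non-zero and compatible with inclusions.

Fix a finite place $\mathfrak P\notin T$ of $k$. By \ref{theo-MP}, we can choose a compact open subgroup $K^{\mathfrak P}$ of the finite adelic points away from $\mathfrak P$ such that
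$$\Lambda=G(F)\cap\bigl(G_0(k_{\mathfrak P})\times K^{\mathfrak P}\bigr)$$
is contained in $R$. By strong approximation $\Lambda$ is dense in $G_0(k_{\mathfrak P})$. As $G_0$ is simply connected, a closed chamber is a strict fundamental domain for the action of $\Lambda$ on the Bruhat--Tits building. The building is simply connected, so $\Lambda$ is the colimit of the stabilizers of the faces of this chamber \cite[II.12.21]{BH}.

These stabilizers are arithmetic subgroups of $R$. The $\varphi_{\Gamma_1}$ therefore glue to a non-zero homomorphism $\Lambda\to\Qm$. But $\Lambda$ is an $S$-arithmetic group of $S$-rank at least $2$, so its abelianization is finite by Margulis's normal subgroup theorem \cite[Chapter VIII]{Ma}. This is a contradiction.

Finally, having finite index, $\Gamma^\flat$ is finitely generated. It is therefore generated by finitely many transvections, to which we apply \ref{lem-in-fuchs}.
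\end{proof}

\rem the vanishing of classes of degree one that are invariant under the commensurator is a known principle, used for instance in \cite{Ve2}.

\subsection{The congruence case}

\begin{theo}\label{theo-congruence}
In cases (R) and (C), if $\Gamma$ is a congruence subgroup then so is $\Gamma^\flat$.
\end{theo}

\begin{proof}
Let $\TC^\flat$ be the family of arithmetic subgroups which contain $\Gamma^\flat$ for some congruence subgroup $\Gamma$. By \ref{theo-index} it contains the groups $\Gamma^\flat$ themselves. It is admissible. It is also stable under the symmetries, which therefore extend to $\wh G$. We must show that $C=C(\TC^\flat)$ is trivial.

Let $c\in C$ and $g\in R$. For every congruence subgroup $\Gamma$ we have $c\in\wh{\Gamma_g}$, so $[c,g]\in\wh{\Gamma^\flat}$ by \ref{lem-commutator}. Hence $[c,g]=1$, and $C$ is central by \ref{lem-central}. In case (C) we have $M(G)=0$, and \ref{lem-meta}(i) ends the proof.

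Assume now that we are in case (R), and let $\chi$ be a continuous character of $C$. Choose a congruence subgroup $\Gamma$ such that $\chi$ vanishes on $C\cap N$, where $N=\wh{\Gamma^\flat}$. Extend $\chi$ to the character $\psi$ of $CN\subset\wh\Gamma$ which vanishes on $N$.

For $x$ timelike, $\Gamma\cap s_x(\Gamma)$ is dense in $\wh\Gamma\cap s_x(\wh\Gamma)$. So $u\,s_x(u)^{-1}\in N$ for every $u$ in the latter group. It follows that
\begin{equation}\label{eq-invariance}
\psi(s_x(u))=\psi(u)\quad\text{whenever $u$ and $s_x(u)$ lie in $CN$.}
\end{equation}

Choose an odd place $\pf$ of $F$, with uniformizer $\varpi$, such that $G$ is split over $F_\pf$, the lattice $L_\pf$ is self-dual, and $K_\pf\subset\pi(N)$. Put $\wh K_\pf=\pi^{-1}(K_\pf)$, a subgroup of $CN$.

We claim that for each anisotropic $z\in V_\pf$, the automorphism $s_z$ of $G(F_\pf)$ lifts to an automorphism $\hat s_z$ of $\pi^{-1}(G(F_\pf))$ such that
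\begin{equation}\label{eq-invariance2}
\psi(\hat s_z(u))=\psi(u)\quad\text{whenever $u$ and $\hat s_z(u)$ lie in $\wh K_\pf$.}
\end{equation}
Indeed the set $F_\pf^\times K_\pf z$ is open in $V_\pf$. By weak approximation at $v_0$ and $\pf$, it contains a timelike vector $x\in V$. Thus $z$ is proportional to $\pi(a)x$ for some $a\in\wh K_\pf$. By \eqref{eq-invariance} we may take $\hat s_z=\Int(a)\,s_x\Int(a)^{-1}$.

Since $V_\pf$ is split and $\dim V\geq4$, the lattice $L_\pf$ contains two orthogonal hyperbolic pairs $(e_1,f_1)$ and $(e_2,f_2)$. Let
$$J=SL(F_\pf e_1\oplus F_\pf e_2)\subset G(F_\pf)$$
be the corresponding long root subgroup, and put
$$\theta=\hat s_{e_1-\varpi f_1}\circ\hat s_{e_1-f_1}.$$
The underlying isometry sends $e_1$ to $\varpi^{-1}e_1$ and $f_1$ to $\varpi f_1$, and fixes their orthogonal complement. So $\theta$ acts on $J$ as conjugation by $\mathrm{diag}(\varpi^{-1},1)$. The reflection $s_{e_1-f_1}$ preserves $L_\pf$. Applying \eqref{eq-invariance2} twice therefore gives
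$$\psi\circ\theta=\psi\quad\text{on }\wh K_\pf\cap\theta^{-1}(\wh K_\pf).$$

Let $J_0=J\cap K_\pf=SL_2(\OC_\pf)$ and $J_1=\theta^{-1}(J_0)$. By Ihara's theorem \cite[II.1.4]{Se2}, $J$ is the amalgam of $J_0$ and $J_1$ along their intersection. The same then holds for their inverse images under $\pi$. The characters $\psi$ of $\pi^{-1}(J_0)$ and $\psi\circ\theta$ of $\pi^{-1}(J_1)$ agree on the intersection. They glue to a character of $\pi^{-1}(J)$ extending $\chi$, which is continuous because $J_0$ is open in $J$.

So $e_\chi$ splits over $J$. By \ref{theo-moore} it splits over the factor $G_0(k_{\mathfrak P})$ of $G(F_\pf)$ which contains $J$. By \ref{lem-meta}(ii) we get $\chi=0$, and hence $C=1$.
\end{proof}

\subsection{The Lefschetz property with torsion coefficients}

Let $\Gamma$ be a torsion-free arithmetic subgroup and $M=\Gamma\backslash X$. Each Fuchsian $H$ gives an immersed totally geodesic surface of finite area
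$$M_H=(\Gamma\cap H(F))\backslash X_H\longrightarrow M.$$
By \ref{theo-index}, the $H_1(M_H,\Zm)$ span a subgroup of finite index of $H_1(M,\Zm)$, whether or not $\Gamma$ is congruence.

\begin{coro}\label{coro-lefschetz}
In cases (R) and (C), suppose that $\Gamma$ is congruence. Then $M^\flat=\Gamma^\flat\backslash X$ is a finite Galois congruence cover of $M$ with the following properties.
\begin{itemize}
\item[(i)] A local system of sets on $M$ whose pull-back to every $M_H$ is trivial becomes trivial on $M^\flat$.
\item[(ii)] The group $\pi_1(M^\flat)$ is generated by the fundamental groups of finitely many surfaces $M^\flat_{H_1},\dots,M^\flat_{H_r}$. Hence, for every abelian group $A$, the restriction
$$H^1(M^\flat,A)\longrightarrow\prod_{i=1}^rH^1(M^\flat_{H_i},A)$$
is injective.
\item[(iii)] In case (C), if $M$ is compact, the group $\Pic^\tau(M^\flat)$ of numerically trivial line bundles injects into the product of the Jacobians of the Shimura curves $M^\flat_{H_i}$.
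\end{itemize}
\end{coro}

\begin{proof}
The first assertion is \ref{theo-congruence}. Parts (i) and (ii) follow from \ref{lem-in-fuchs}, because $\Gamma^\flat$ is generated by finitely many transvections. For (iii), take $A=\Rm/\Zm$ in (ii), and use the functorial isomorphism $\Pic^\tau(Y)\simeq H^1(Y,\Rm/\Zm)$ for $Y$ smooth and projective.
\end{proof}

\section{Subgroups that are congruence over surfaces}

From now on we are in case (R) or (C).

\subsection{Definition and statement}

\begin{defi}
An arithmetic subgroup $\Delta$ is \emph{congruence over surfaces} if $\Delta\cap H(F)$ is a congruence subgroup of $H$ for every Fuchsian $H$. We write $\TC^{\rm s}$ for the family of these subgroups.
\end{defi}

This family is admissible and stable under the symmetries. In this section $\wh G$ and $C$ refer to $\TC^{\rm s}$.

\rem the congruence kernel of each Fuchsian $H$ maps to the congruence kernel of $G$. The group $C$ is the quotient of the latter by the closed subgroup generated by all these images.

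\begin{theo}\label{theo-hartogs}
The group $C$ is central in $\wh G$, and its Pontryagin dual is $M(G)$. Consequently:
\begin{itemize}
\item in case (C), a subgroup which is congruence over surfaces is a congruence subgroup;
\item in case (R), such a subgroup is normal in its congruence closure, with cyclic quotient of order dividing the number $w$ of roots of unity of $k$, and the order $w$ occurs.
\end{itemize}
\end{theo}

\rem the field $k$ has a real place, so that $w=2$, unless $n=3$ and $F=\Qm$. This gives the values of $w$ stated in the introduction.

\subsection{Centrality}

Put $\Gamma_L=G(F)\cap\prod_vK_v$. Passing to normal cores shows that the members of $\TC^{\rm s}$ which are normal subgroups of $\Gamma_L$ form a basis of neighbourhoods of $1$.

\begin{prop}\label{prop-uniform}
Let $\Delta\in\TC^{\rm s}$ be a normal subgroup of $\Gamma_L$, and let $y$ be timelike. There is a congruence subgroup $\Gamma'$ with the following property, for every Fuchsian $H$ whose space $W$ contains $y$.
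\begin{itemize}
\item[(i)] In case (C), $\Gamma'\cap H(F)\subset\Delta$.
\item[(ii)] In case (R), $u\,s_y(u)\in\Delta$ for all $u\in\Gamma'\cap s_y(\Gamma')\cap H(F)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $f:\Gamma_L\to\Gamma_L/\Delta$ be the projection, and let $m$ be the order of its target. Let $\Sigma$ be the finite set of finite places which divide $m$ or are not good for $y$. With the notation of \ref{lem-bad}, put
$$\Gamma'=G(F)\cap\Bigl(\prod_{v\in\Sigma}K_v(m)\times\prod_{v\notin\Sigma}K_v\Bigr).$$

Fix $H$. The group $\Gamma_L\cap H(F)$ is dense in $\prod_vK_{H,v}$, and $\Delta\cap H(F)$ is congruence. So the restriction of $f$ extends to a continuous homomorphism
$$f_H:\prod_vK_{H,v}\longrightarrow\Gamma_L/\Delta.$$
By continuity, $f_H$ kills an element as soon as it kills each of its local components.

Let $\gamma$ be an element of $\Gamma'\cap H(F)$ in case (C), and $\gamma=u\,s_y(u)$ in case (R). In the latter case $\gamma$ also lies in $\Gamma'\cap H(F)$, since $s_y$ preserves $H$. For $v\in\Sigma$, the component $\gamma_v$ is an $m$-th power in $K_{H,v}$ by \ref{lem-bad}, so $f_H(\gamma_v)=1$. For $v\notin\Sigma$, we have $f_H(\gamma_v)=1$ by \ref{lem-good}. Hence $\gamma\in\Delta$.
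\end{proof}

\begin{coro}\label{coro-central}
The group $C$ is central in $\wh G$.
\end{coro}

\begin{proof}
The maps $t_x$ extend continuously to $\wh G$ and preserve $C$. The identity \eqref{eq-telescope} remains valid for $\gamma\in\wh G$. Let $c\in C$, and let $x$ be timelike.

\smallskip\noindent\emph{Case (C).} Take $\Delta$ and $\Gamma'$ as in \ref{prop-uniform}, with $y=x$. For $\gamma\in\Gamma'\cap s_x(\Gamma')$, the element $t_x(\gamma)$ lies in $\Gamma'$. By \ref{lem-in-fuchs} it also lies in a Fuchsian subgroup whose space contains $x$. So $t_x(\gamma)\in\Delta$.

As $c$ is a limit of such $\gamma$, we get $t_x(c)\in\wh\Delta$. This holds for all $\Delta$, so $t_x(c)=1$. By \eqref{eq-telescope} the group $R$ centralizes $C$, and \ref{lem-central} applies.

\smallskip\noindent\emph{Case (R).} Let $y$ be any timelike vector, and take $\Delta$ and $\Gamma'$ as in \ref{prop-uniform}. The elements $\gamma$ such that $\gamma$, $s_x(\gamma)$, $s_y(\gamma)$ and $s_ys_x(\gamma)$ all lie in $\Gamma'$ form a congruence subgroup. For such $\gamma$, the element $u=t_x(\gamma)$ lies in $\Gamma'\cap s_y(\Gamma')$. It also lies in $\Spin(W)$, for any three-dimensional $W$ containing the three vectors $x$, $\gamma x$ and $y$. Hence $u\,s_y(u)\in\Delta$. Passing to the limit as above, we obtain
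$$s_y(t_x(c))=t_x(c)^{-1}\qquad\text{for all timelike }x,y\text{ and all }c\in C.$$

An even product of symmetries therefore fixes $t_x(c)$. In other words, $t_x(c)$ belongs to the centralizer $Z$ of $R$ in $C$. The closure of $R$ contains $C$ by \ref{theo-MP}, so $Z$ is abelian.

By \eqref{eq-telescope} we have $[c,g]\in Z$ for all $g\in R$. The identity
$$[c,gg']=[c,g]\cdot g[c,g']g^{-1}$$
then shows that $g\mapsto[c,g]$ is a homomorphism from $R$ to $Z$. So $[R,R]$ centralizes $C$. It is a non-central normal subgroup of $G(F)$, and \ref{lem-central} applies again.
\end{proof}

\subsection{Kubota symbols}

\begin{proof}[Proof of Theorem \ref{theo-hartogs}]
By \ref{coro-central} and \ref{lem-meta}(i), the dual of $C$ embeds in $M(G)$. We show that this embedding is onto.

Let $e\in M(G)$ be represented by an extension $\mathcal E$, with a section $\sigma$ over $G(F)$. Like every topological central extension of $G(\Af)$ by $\Rm/\Zm$, it has a continuous homomorphic section $\sigma'$ over some compact open subgroup $K$. On $\Gamma=G(F)\cap K$ the two sections differ by a character
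$$\kappa=\sigma/\sigma':\Gamma\longrightarrow\Rm/\Zm,$$
the \emph{Kubota symbol} of $e$.

Let $H$ be Fuchsian. Since $M(H)=0$, the extension has a continuous section $\sigma''$ over $H(\Af)$. On $\Gamma\cap H(F)$, the character $\kappa$ is the sum of $\sigma/\sigma''$ and $\sigma''/\sigma'$. The first is a character of $H(F)$, so it vanishes on a congruence subgroup by \ref{theo-MP}. The second is a continuous character of the profinite group $K\cap H(\Af)$, so it does too. Hence $\kappa$ vanishes on a congruence subgroup of $H$.

The same argument applies to $G$ and the trivial class $we$. It shows that $w\kappa$ vanishes on a congruence subgroup of $G$. As $\Gamma$ is finitely generated, $\kappa$ has finite image. Therefore $\ker\kappa\in\TC^{\rm s}$.

The section $\sigma$ agrees with $\sigma'$ on $\ker\kappa$, so it is continuous for the topology defined by $\TC^{\rm s}$. It extends to a homomorphism $\wh G\to\mathcal E$ over $G(\Af)$. The restriction $\chi$ of this homomorphism to $C$ satisfies $e_\chi=e$.

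Thus $C$ is trivial in case (C), and cyclic of order $w$ in case (R). The congruence closure of $\Delta\in\TC^{\rm s}$ is $G(F)\cap C\wh\Delta$. It contains $\Delta$ as a normal subgroup, with quotient $C/(C\cap\wh\Delta)$. This quotient is all of $C$ once $\Delta$ is small enough.
\end{proof}

\rem there is no conflict with \ref{theo-congruence}. A Kubota symbol with $e\neq0$ is congruence on each surface, but that theorem shows that it cannot vanish on all the surfaces of any one congruence manifold.

\subsection{A question in higher degree}\label{para-question}

In case (R), each surface $M_H$ lies in an immersed totally geodesic hypersurface of finite volume. Corollary \ref{coro-lefschetz} therefore answers the following question positively for $i=1$.

\begin{ques}
Let $M$ be a compact real hyperbolic congruence $n$-manifold of simplest type, $l$ a prime, and $2i\leq n-1$. If a class of $H^i(M,\mathbb F_l)$ vanishes on every closed totally geodesic hypersurface, does it vanish on some congruence cover of $M$?
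\end{ques}

We have no result for $i\geq2$, where we know of no analogue of the identity \eqref{eq-telescope}.

\end{document}
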